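\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bQ}{\mathbf{Q}}
\DeclareMathOperator{\acc}{acc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem{problem}{Problem}

\title{Optimal exponents in the sample-based simulation of adaptive local algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An algorithm is \textit{sample-based} if all it sees of its input $x\in\Sigma^n$ is a random set of coordinates. Following Goldreich and Ron, and Fischer, Lachish and Vasudev, one asks how many samples can replace $q$ freely chosen queries. Dall'Agnol, Gur and Lachish showed that $n^{1-1/O(q^2\log^2q)}$ samples suffice for all \textit{robust} algorithms, a class that includes property testers and relaxed local decoders. Goldberg, Gur and Saraogi removed the quadratic loss for non-adaptive decoders.

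In this paper, we determine the exponent for arbitrary robust algorithms, which may be adaptive and may have two-sided error. If the gap between the acceptance probabilities is $\delta$, then $O(n^{1-(\delta-\varepsilon)/q}\log|\Sigma|)$ samples suffice, and the constant does not depend on $q$. For large $q$, some problems require $\Omega(n^{1-(\delta+\varepsilon)/q})$ samples. It follows that every binary relaxed locally decodable code with $k$ message bits, linear or not, has length $\Omega(k^{1+1/(4q)})$. This matches the known constructions up to the constant in the exponent, and shows that constant rate requires $\Omega(\log n)$ queries.

The proof resembles the scheme that Kupavskii and Noskov used for the Duke--Erd\H os sunflower problem: a spread approximation, followed by a simplification of the approximating object.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

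Throughout, $[n]=\{1,\ldots,n\}$, $\Sigma$ is a finite alphabet with at least two letters, and $\Sigma^n$ carries the Hamming distance. A \textit{$q$-query algorithm} is a randomized algorithm that reads at most $q$ coordinates of $x\in\Sigma^n$ and then accepts or rejects. We write $\acc(x)$ for its acceptance probability. Unless it is declared \textit{non-adaptive}, each query may depend on the earlier answers. A \textit{$p$-sampler} makes no queries. It receives a set $\bW$ that contains each element of $[n]$ independently with probability $p$, together with the letters of $x$ on $\bW$. It \textit{solves} a problem $(\cY,\cN)$, where $\cY,\cN\subset\Sigma^n$, if it accepts each $x\in\cY$ and rejects each $x\in\cN$ with probability at least $2/3$.

In general, samples cannot replace queries: one query reveals $x_1$, while a sampler is unlikely to see it. The situation changes when the answer does not hinge on a few coordinates. The following is a one-sided form of a notion due to Dall'Agnol, Gur and Lachish~\cite{DGL}.

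\begin{definition}\label{def:robust}
An algorithm is {\em $(\delta,\Delta)$-robust} for $(\cY,\cN)$ if, for some $s\in[0,1-\delta]$,
\begin{itemize}
\item $\acc(x)\ge s+\delta$ for all $x\in\cY$;
\item $\acc(z)\le s$ for all $z$ within distance $\Delta$ of $\cN$.
\end{itemize}
\end{definition}

In the main examples, $\delta=1/3$ and $\Delta$ is linear in $n$. We study the following problem, which goes back to Goldreich and Ron~\cite{GR} and was considered in this generality in~\cite{DGL}.

\begin{problem}\label{prob}
Suppose that $(\cY,\cN)$ has a $(\delta,\Delta)$-robust $q$-query algorithm. For how small a value of $p$ must it be solvable by a $p$-sampler?
\end{problem}

The first source of Problem~\ref{prob} is property testing. A string is \textit{$\alpha$-far} from $\Pi\subset\Sigma^n$ if its distance from $\Pi$ exceeds $\alpha n$. An \textit{$\alpha$-tester} for $\Pi$ accepts members of $\Pi$ and rejects $\alpha$-far strings, each with probability at least $2/3$. Goldreich and Ron~\cite{GR} showed that $O(n^{1-1/q})$ samples suffice for a class of testers whose individual queries are nearly uniformly distributed. Fischer, Lachish and Vasudev~\cite{FLV} used sunflower-like structures to treat all non-adaptive testers, with $n^{1-1/\mathrm{poly}(q)}$ samples.

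The second source is coding theory. A map $E:\{0,1\}^k\to\{0,1\}^n$ is a \textit{$(q,\rho)$-relaxed locally decodable code} if for each $i\in[k]$ there is a $q$-query algorithm with outputs in $\{0,1,\bot\}$ such that, for every message $y$,
\begin{itemize}
\item on $E(y)$, it outputs $y_i$ with probability at least $2/3$;
\item on any string within distance $\rho n$ of $E(y)$, it outputs $1-y_i$ with probability at most $1/3$.
\end{itemize}
These codes were introduced by Ben-Sasson, Goldreich, Harsha, Sudan and Vadhan~\cite{BGHSV}. For large constant $q$, they exist with $n=k^{1+O(1/q)}$, see~\cite{BGHSV,AS}. A lower bound on $n$ follows from any answer to Problem~\ref{prob}, since one sample serves all $k$ message bits at once. Katz and Trevisan~\cite{KT} argued in this way for ordinary locally decodable codes, and Gur and Lachish~\cite{GL} obtained the first superlinear bound for relaxed ones.

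To the best of our knowledge, the strongest result for adaptive algorithms is the following.

\begin{theorem}[\cite{DGL}]\label{thm:DGL}
Fix $q\ge2$, $\Sigma$, $\alpha$ and $\rho$. A property with a $q$-query $\alpha$-tester can be $2\alpha$-tested from $n^{1-1/O(q^2\log^2q)}$ samples. Every $(q,\rho)$-relaxed locally decodable code satisfies $n\ge k^{1+1/O(q^2\log^2q)}$ for large $k$.
\end{theorem}

Recently, Goldberg, Gur and Saraogi~\cite{GGS} brought spread set systems into the subject and proved $n\ge k^{1+\Omega(1/q)}$ for codes with non-adaptive decoders. By a reduction of Goldberg~\cite{Gol}, this covers linear codes. Their paper is the closest to ours.

We make no assumption on adaptivity or linearity, and we allow $q$ and $\Sigma$ to grow with $n$. Here is a simple form of our result. The full statement is given in Section~\ref{sec:main}.

\begin{theorem}\label{thm:testers}
There is an absolute constant $C$ such that every property $\Pi\subset\Sigma^n$ with a $q$-query $\alpha$-tester can be $2\alpha$-tested by a $p$-sampler with
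\[
p\le C\ln|\Sigma|\cdot(\alpha n)^{-1/(4q)}.
\]
\end{theorem}

Example~\ref{ex} shows that the exponent has the right order. For general robust algorithms we also find the constant: the optimal exponent in Problem~\ref{prob} is $(\delta+o(1))/q$ as $q\to\infty$. For codes, we obtain the following.

\begin{theorem}\label{thm:codes}
There is an absolute constant $C$ such that every $(q,\rho)$-relaxed locally decodable code satisfies
\[
k\le Cn(\rho n)^{-1/(4q)}.
\]
In particular, for fixed $\rho$ we have $n=\Omega(k^{1+1/(4q)})$, and $n=O(k)$ implies $q=\Omega(\log n)$.
\end{theorem}

Thus the least length of a relaxed locally decodable code is $k^{1+\Theta(1/q)}$. For constant rate, $(\log n)^{2+o(1)}$ queries are enough~\cite{CY}. We do not know of an earlier lower bound of order $\log n$, even for linear codes. It depends on the fact that $C$ is independent of $q$.

Let us describe the method. Building on the work of Alweiss, Lovett, Wu and Zhang~\cite{ALWZ}, Kupavskii and Zakharov~\cite{KZ} introduced \textit{spread approximations}. Up to a small remainder, a family of sets is written in terms of small kernels with spread families of petals, and a spread family has many disjoint petals inside a random set. In their work on forbidden sunflowers, Kupavskii and Noskov~\cite{KN} follow this step by a \textit{simplification}. The kernels are peeled until the remaining ones can be counted, with a bound that does not involve the size of the ground set.

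Our proof has two similar steps. On an input from $\cY$, we approximate the random query set by one kernel $K$ with spread petals. This step is a variant of the robust daisy lemma of~\cite{GGS}, and the idea of choosing a common kernel by averaging over scales is theirs. As in~\cite{FLV,GL,DGL,GGS}, the sampler then tries all possible letters on the kernel.

The difficulty is that, for an adaptive algorithm, the kernel depends on the input. The sampler has to try all kernels, and there are about $(n|\Sigma|)^h$ choices of a kernel of size $h$ with its letters. Our simplification lemma peels the kernel until it satisfies a Hall-type condition. It then shows that, for given decision trees, only $(2|\Sigma|)^h$ choices remain, whatever the values of $n$ and $q$. This is the main new ingredient.

Section~\ref{sec:notation} fixes the notation. Section~\ref{sec:main} states the main result and the matching lower bound. The spread approximation is constructed in Section~\ref{sec:prelim}, and the main result is proved in Section~\ref{sec:proof}. We deduce Theorems~\ref{thm:testers} and~\ref{thm:codes} in Section~\ref{sec:appl} and prove the lower bound in Section~\ref{sec:lower}.

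\section{Notation}\label{sec:notation}

We view a $q$-query algorithm as a probability measure $\mu$ on deterministic decision trees of depth at most $q$. The set of coordinates that a tree $T$ reads on input $z$ is denoted by $Q(T,z)$. If $z'$ agrees with $z$ on $Q(T,z)$, then $T$ has the same run on $z$ and $z'$.

A \textit{patch} is a pair $(K,\kappa)$ with $K\subset[n]$ and $\kappa\in\Sigma^K$. We call $K$ its \textit{kernel} and $|K|$ its \textit{size}. We write $x^\kappa$ for the string that equals $\kappa$ on $K$ and $x$ elsewhere. When $x$ and the patch are fixed, the \textit{petal} of $T$ is
\[
P(T)=Q(T,x^\kappa)\setminus K.
\]
Petals may be empty, and an empty petal is disjoint from every petal.

\section{Main result}\label{sec:main}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $q,M$ be positive integers, let $\Delta>0$, and let $0<\varepsilon\le\delta-q/M$. If $(\cY,\cN)$ has a $(\delta,\Delta)$-robust $q$-query algorithm, then it is solved by a $p$-sampler with
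\begin{equation}\label{eq:main}
p\le C\varepsilon^{-7}\ln|\Sigma|\cdot\Delta^{-1/(M-1)}.
\end{equation}
\end{theorem}

For any $\varepsilon\in(0,\delta)$ we may take $M=\lceil q/(\delta-\varepsilon)\rceil$, and then $1/(M-1)>(\delta-\varepsilon)/q$. The next theorem shows that $\delta$ cannot be replaced here by a larger number.

\begin{theorem}\label{thm:lower}
Let $\delta\in(0,1)$, $\varepsilon>0$ and $q\ge q_0(\delta,\varepsilon)$. There are an alphabet $\Sigma$ and constants $\rho,c>0$ such that, for infinitely many $n$, some problem in $\Sigma^n$ has a non-adaptive $(\delta,\rho n)$-robust $q$-query algorithm and is solved by no $p$-sampler with
\[
p\le c\,n^{-(\delta+\varepsilon)/q}.
\]
\end{theorem}

In particular, the bound $O(n^{1-1/q})$ for uniformly distributed queries does not extend to all robust algorithms. For testers, a standard construction (cf.~\cite{GR}) shows that Theorem~\ref{thm:testers} is tight up to the constant in the exponent.

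\begin{example}\label{ex}
Let $\Sigma$ be a field with $|\Sigma|\ge\max\{32,2d\}$, and let $2d$ divide $n$. Split $[n]$ into blocks of length $2d$. Let $\Pi$ consist of the strings in which every block lists the values of a polynomial of degree less than $d$ at $2d$ fixed points.
\end{example}

Since $(7/8)^9<1/3$, checking nine random blocks is a $\frac18$-tester with $q=18d$. At most $2^n|\Sigma|^{3n/4}$ strings are within distance $n/4$ of $\Pi$, so a random string is $\frac14$-far with probability at least $1-2^{-n/4}$. Samples from a random string and from a random member of $\Pi$ have the same law unless $\bW$ has more than $d$ elements in some block. This happens with probability at most $n(4p)^d$. Hence, for large $n$, a $\frac14$-testing sampler needs $n(4p)^d\ge1/4$, which gives $p\ge n^{-18/q}/16$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spread approximation}

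A random set $\bQ$ is \textit{$b$-spread} if $\PP(S\subset\bQ)\le b^{-|S|}$ for all $S$. The next lemma gives more than this for the petals: each non-empty subset $S$ of a petal satisfies $\PP(S\subset\bQ)\le b^{-i-|S|}$, while the kernel has size $O(b^i)$. Compare it with the spread lemma of~\cite{GGS}.

\begin{lemma}\label{lem:spread}
Let $\bQ$ be a random subset of $[n]$ of size at most $q$, and put $w(v)=\PP(v\in\bQ)$. Let $b\ge2$, let $M\ge q$ be an integer, and let $0<\eta\le1/2$. Then there are $i\in\{0,\ldots,M-1\}$, a set $K\subset[n]$ and a family $\cR$ such that
\begin{enumerate}
\item $|K|\le2b^i/\eta$;
\item $\PP(\bQ\in\cR)\le q/M+2\eta$;
\item for each possible value $Q\notin\cR$ of $\bQ$, the elements of $Q\setminus K$ can be ordered as $v_1,v_2,\ldots$ so that $w(v_j)\le b^{-i-j}$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We ignore the elements with $w(v)=0$. Define the \textit{level} $\ell(v)\ge0$ of $v$ as the integer with $b^{-\ell(v)-1}<w(v)\le b^{-\ell(v)}$. Put $K_i=\{v:\ell(v)<i\}$. Then
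\begin{equation}\label{eq:kernels}
\sum_{i\ge0}|K_i|b^{-i}=\sum_v\sum_{i>\ell(v)}b^{-i}\le2\sum_v w(v)\le2q.
\end{equation}

Call $i\ge0$ \textit{bad} for $Q$ if, for some $j\ge1$, at least $j$ elements of $Q$ have their levels in the interval $\{i,\ldots,i+j-1\}$. We claim that at most $q$ values are bad for any $Q$ with $|Q|\le q$. Take the least bad value together with such an interval, then the least bad value to the right of that interval, and so on. The chosen intervals are disjoint and cover all bad values. Each of them contains the levels of at least as many elements of $Q$ as its length, so their total length is at most $q$.

By~\eqref{eq:kernels}, at least $M-\eta q$ values $i\in\{0,\ldots,M-1\}$ satisfy $|K_i|\le2b^i/\eta$. One of these is bad for $\bQ$ with probability at most
\[
\frac{q}{M-\eta q}\le\frac qM\cdot\frac1{1-\eta}\le\frac qM+2\eta.
\]
Fix this $i$, put $K=K_i$, and let $\cR$ consist of the sets for which $i$ is bad. For $Q\notin\cR$, order $Q\setminus K$ by non-decreasing level. If $\ell(v_j)\le i+j-1$, then $v_1,\ldots,v_j$ show that $i$ is bad. Hence $\ell(v_j)\ge i+j$.
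\end{proof}

\subsection{Intersections of petals}

Because of the extra factor $b^{-i}$, a second moment estimate will be enough to find disjoint petals in a random set.

\begin{claim}\label{cl:overlap}
In the setting of Lemma~\ref{lem:spread}, let $2/b\le p\le1$, and let $P=Q\setminus K$ for a possible value $Q\notin\cR$. Then
\[
\EE\left[p^{-|P\cap\bQ|}\,\mathbf 1\{P\cap\bQ\ne\varnothing\}\right]\le\frac{2b^{-i}}{bp}.
\]
\end{claim}

\begin{proof}
If $j$ is the largest index with $v_j\in\bQ$, then $|P\cap\bQ|\le j$. So the expectation is at most $\sum_j w(v_j)p^{-j}\le b^{-i}\sum_{j\ge1}(bp)^{-j}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{The sampler}

Let $\mu$ be the given algorithm, and let $s$ be as in Definition~\ref{def:robust}. Note that $M>q$, so $M\ge2$. Put $\eta=\varepsilon/8\le1/8$ and
\[
A=\left\lceil\eta^{-2}\big(\ln(2|\Sigma|)+8\ln(1/\eta)+2\big)\right\rceil,\qquad
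B=\frac{6A}{\eta^3},\qquad
b=\left(\frac{\eta\Delta}{3}\right)^{\frac1{M-1}}.
\]
For a large absolute constant $C$, the right-hand side of~\eqref{eq:main} is at least $2B/b$. If $b<B$, we may therefore take $p=1$ and read the whole input. So assume that $b\ge B$, and put $p=1/\lfloor b/B\rfloor$. Then $B/b\le p\le2B/b$.

For each \textit{scale} $i\in\{0,\ldots,M-1\}$, put
\[
m_i=\lceil2b^i/\eta\rceil,\qquad N_i=Am_i.
\]
The numbers $m_i$ are distinct, and $16\le m_i\le3b^i/\eta\le\Delta$.

At scale $i$, the sampler draws a list $(T_a)$ of independent trees from $\mu$. Each position $a$ of the list has a \textit{type} $j\in\{0,\ldots,q\}$ fixed in advance, and there are $N_ip^{-j}$ positions of type $j$. Given a patch $(K,\kappa)$, we call a position $a$ \textit{visible} if $P(T_a)\subset\bW$ and $|P(T_a)|$ equals the type of $a$.

\begin{definition}
A {\em certificate} at scale $i$ is a patch $(K,\kappa)$ of size at most $m_i$ together with a set $J$ of at least $(s+4\eta)N_i$ visible positions, such that the trees $T_a$, $a\in J$, accept $x^\kappa$ and have pairwise disjoint petals.
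\end{definition}

The sampler accepts if and only if there is a certificate at some scale. It can decide this from the sample. For each patch it runs each tree, answers from $\kappa$ on $K$ and from the sample on $\bW\setminus K$, and discards the tree if any other coordinate is requested.

\subsection{Correctness}

\textbf{Case 1. We have $x\in\cY$.} Apply Lemma~\ref{lem:spread} to $\bQ=Q(T,x)$ with $T\sim\mu$, and obtain $i$, $K$ and $\cR$. Write $N=N_i$. We use the patch with $\kappa=x|_K$, so that $x^\kappa=x$. Let $\cG$ be the set of trees that accept $x$ and satisfy $Q(T,x)\notin\cR$. Then
\[
\mu(\cG)\ge s+\delta-q/M-2\eta\ge s+6\eta.
\]

Let $X$ be the number of visible positions $a$ with $T_a\in\cG$. Let $Y$ be the number of ordered pairs of distinct such positions whose petals intersect. A petal of size $j$ lies in $\bW$ with probability $p^j$, and there are $Np^{-j}$ positions of type $j$. Hence $\EE X=N\mu(\cG)$. In the same way, using Claim~\ref{cl:overlap},
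\[
\EE Y\le N^2\sum_{\substack{T,T'\in\cG\\P(T)\cap P(T')\ne\varnothing}}\mu(T)\mu(T')\,p^{-|P(T)\cap P(T')|}
\le N^2\cdot\frac{2b^{-i}}{bp}\le\frac{6A}{\eta B}N=\eta^2N.
\]
Disjoint petals lie in $\bW$ independently, so $\EE X^2\le\EE X+(\EE X)^2+\EE Y$. Thus the variance of $X$ is at most $2N$. As $N\ge2\eta^{-3}$, the inequalities of Chebyshev and Markov give
\[
\PP\big(X<(s+5\eta)N\big)\le\frac{2}{\eta^2N}\le\eta,\qquad\PP(Y>\eta N)\le\eta.
\]
If neither event occurs, we delete one position from each intersecting pair and get a certificate. So the sampler accepts with probability at least $1-2\eta\ge3/4$.

\medskip
\textbf{Case 2. We have $x\in\cN$.} Here we must exclude all patches at once. We first reduce them to a special form.

\begin{definition}
Fix $x$. A patch $(K,\kappa)$ is {\em tight} for a sequence of trees $(T_a)_{a\in J}$ if
\begin{itemize}
\item the petals $P(T_a)$, $a\in J$, are pairwise disjoint;
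\item every $U\subset K$ meets $Q(T_a,x^\kappa)$ for at least $4|U|$ indices $a\in J$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:simpl}
Fix $x\in\Sigma^n$ and a finite sequence of trees $(T_a)_{a\in J}$.
\begin{enumerate}
\item[(i)] Suppose that their petals for a patch $(K,\kappa)$ are pairwise disjoint. Then there are $K'\subset K$ and $J_0\subset J'\subset J$, with $|J'|\ge|J|-4|K|$ and $|J_0|=4|K'|$, such that $(K',\kappa|_{K'})$ is tight for $(T_a)_{a\in J_0}$, and each $T_a$ with $a\in J'$ has the same run and the same petal for both patches.
\item[(ii)] For each $h\ge0$, at most $(2|\Sigma|)^h$ patches of size $h$ are tight for $(T_a)_{a\in J}$.
\end{enumerate}
\end{lemma}

The lemma is proved in Section~\ref{sec:simpl}. Fix a scale $i$, and write $m=m_i$, $N=N_i$ and $r=\lceil\eta N\rceil$. For $0\le h\le m$, let $Z_h$ count the triples that consist of a patch $(K,\kappa)$ of size $h$, a set $J_0$ of $4h$ positions, and a sequence of $r$ further distinct positions, such that
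\begin{itemize}
\item all $4h+r$ positions are visible and have pairwise disjoint petals;
\item the patch is tight for $(T_a)_{a\in J_0}$;
\item the $r$ further trees accept $x^\kappa$.
\end{itemize}

Suppose that there is a certificate at scale $i$, and apply Lemma~\ref{lem:simpl}(i) to it. Since $8m\le\eta N$, we have $|J'\setminus J_0|\ge(s+3\eta)N$. Any $r$ distinct positions of $J'\setminus J_0$ complete $(K',\kappa|_{K'})$ and $J_0$ to a triple. Therefore
\begin{equation}\label{eq:many}
\sum_{h=0}^mZ_h\ge\big((s+2\eta)N\big)^r.
\end{equation}

\begin{claim}\label{cl:moment}
We have $\displaystyle\EE Z_h\le\frac{N^{4h}}{(4h)!}\,(2|\Sigma|)^h\,(sN)^r$.
\end{claim}

\begin{proof}
Put $t=4h+r$. Given trees $S_1,\ldots,S_t$, call a patch of size $h$ \textit{suitable} if it is tight for $S_1,\ldots,S_{4h}$ and the last $r$ trees accept $x^\kappa$. For $\mathbf j=(j_1,\ldots,j_t)$, let $e(\mathbf j)$ be the expected number of suitable patches for which the petals have sizes $j_1,\ldots,j_t$, when the trees are drawn independently from $\mu$.

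Order $J_0$, which multiplies the count by $(4h)!$. There are at most $N^tp^{-(j_1+\cdots+j_t)}$ sequences of distinct positions with types $\mathbf j$. Once the trees and the patch are fixed, the petals do not depend on $\bW$. If they are disjoint and have sizes $\mathbf j$, then they all lie in $\bW$ with probability $p^{j_1+\cdots+j_t}$. Hence
\[
(4h)!\,\EE Z_h\le N^t\sum_{\mathbf j}e(\mathbf j).
\]
The sum is the expected number of all suitable patches. Expose $S_1,\ldots,S_{4h}$ first. By Lemma~\ref{lem:simpl}(ii), at most $(2|\Sigma|)^h$ patches are tight for them. For each of these, $x^\kappa$ is within distance $h\le\Delta$ of $x\in\cN$, so the last $r$ trees all accept it with probability at most $s^r$.
\end{proof}

Since $s+2\eta\le1$, we have $s/(s+2\eta)\le1-2\eta$. Also,
\[
\sum_{h=0}^m\frac{N^{4h}}{(4h)!}\le\eta^{-8m}\sum_{h=0}^m\frac{(\eta^2N)^{4h}}{(4h)!}\le\eta^{-8m}e^{\eta^2N}.
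\]
By~\eqref{eq:many}, Claim~\ref{cl:moment} and Markov's inequality, a certificate at scale $i$ exists with probability at most
\[
(2|\Sigma|)^m\eta^{-8m}e^{\eta^2N}(1-2\eta)^r\le\left(2|\Sigma|\,\eta^{-8}e^{-\eta^2A}\right)^m\le e^{-2m}.
\]
Summing over the scales, we see that the sampler accepts with probability at most $\sum_{m\ge16}e^{-2m}<1/3$. It remains to prove Lemma~\ref{lem:simpl}.

\subsection{Proof of Lemma~\ref{lem:simpl}: simplifying the kernel}\label{sec:simpl}

\begin{proof}[Proof of (i)]
Start with $K'=K$ and $J'=J$. As long as some $U\subset K'$ is queried by fewer than $4|U|$ of the trees indexed by $J'$, remove these trees from $J'$ and remove $U$ from $K'$. Here all trees are run on $x^\kappa$. At most $4|K|$ trees are removed in total. The remaining trees read nothing in $K\setminus K'$, so restricting the patch to $K'$ changes neither their runs nor their petals.

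At the end, every $U\subset K'$ is queried by at least $4|U|$ of the remaining trees. By Hall's theorem, we can assign to each $v\in K'$ four indices in $J'$ whose trees query $v$, with no index used twice. Let $J_0$ be the set of assigned indices.
\end{proof}

For part (ii), we show that any tight patch helps to locate an element of any other.

\begin{claim}\label{cl:two}
Let $(K,\kappa)$ and $(K',\kappa')$ be tight patches of size $h$ that both extend a patch $(K_0,\kappa_0)$ of size less than $h$. Put $U'=K'\setminus K_0$, and let $I$ be the set of indices $a$ for which $Q(T_a,x^{\kappa'})$ meets $U'$. Then $I\ne\varnothing$. For at least half of the indices $a\in I$, the first element of $U'$ that $T_a$ queries on $x^{\kappa'}$ belongs to $K$.
\end{claim}

\begin{proof}
Put $U=K\setminus K_0$ and $u=|U|=|U'|\ge1$. By tightness, $|I|\ge4u$. For $a\in I$, let $v_a$ be the first element of $U\cup U'$ that $T_a$ queries on $x^{\kappa'}$. The strings $x^\kappa$ and $x^{\kappa'}$ agree outside $U\cup U'$, so the two runs of $T_a$ coincide until $v_a$ is requested. Thus $v_a$ is queried in both runs.

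If $v_a\in U'\setminus U$, then $v_a$ lies in the petal of $T_a$ for $(K,\kappa)$. These petals are disjoint, so this happens for at most $u$ indices. If $v_a\in U\setminus U'$, then $v_a$ lies in the petal of $T_a$ for $(K',\kappa')$, and this also happens for at most $u$ indices. For the remaining indices, of which there are at least $|I|-2u\ge|I|/2$, we have $v_a\in U\cap U'$, as required.
\end{proof}

\begin{proof}[Proof of (ii)]
Fix an order on all patches. We build a random patch in $h$ steps, starting from the empty one. If the current patch is $(K_0,\kappa_0)$, we do the following.
\begin{enumerate}
\item Take the first tight patch $(K',\kappa')$ of size $h$ that extends $(K_0,\kappa_0)$. If there is none, stop with no output.
\item Define $U'$ and $I$ as in Claim~\ref{cl:two}, and choose $a\in I$ uniformly at random. Let $v$ be the first element of $U'$ that $T_a$ queries on $x^{\kappa'}$.
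\item Add $v$ to $K_0$, and give it a uniformly random letter.
\end{enumerate}
Let $(K,\kappa)$ be any tight patch of size $h$. If it extends the current patch, then the procedure does not stop. By Claim~\ref{cl:two}, it also extends the next patch with probability at least $1/(2|\Sigma|)$. So the output equals $(K,\kappa)$ with probability at least $(2|\Sigma|)^{-h}$. For different patches these events are disjoint, and the bound follows.
\end{proof}

\section{Testers and codes}\label{sec:appl}

In both applications we use Theorem~\ref{thm:main} with $s=\delta=1/3$, $M=4q$ and $\varepsilon=1/12$. It gives a $p$-sampler with
\begin{equation}\label{eq:standard}
p\le C'\ln|\Sigma|\cdot\Delta^{-1/(4q)}
\end{equation}
for an absolute constant $C'$. (If $\Delta<1$, then $p=1$ will do.)

\subsection{Proof of Theorem~\ref{thm:testers}}

Let $\cY=\Pi$, and let $\cN$ consist of the $2\alpha$-far strings. Every string within distance $\alpha n$ of $\cN$ is $\alpha$-far from $\Pi$. So the tester is $(1/3,\alpha n)$-robust for $(\cY,\cN)$, and~\eqref{eq:standard} applies. \qed

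\subsection{Proof of Theorem~\ref{thm:codes}}

For $i\in[k]$, put $\cY_i=\{E(y):y_i=1\}$ and $\cN_i=\{E(y):y_i=0\}$. Run the $i$-th decoder and accept if it outputs $1$. This algorithm is $(1/3,\rho n)$-robust for $(\cY_i,\cN_i)$. A sampler may discard part of its sample, so all $k$ problems are solved by $p$-samplers with a common $p$ that satisfies~\eqref{eq:standard}.

We finish with the entropy argument of~\cite{KT}. Let $y$ be a uniformly random message, and let $S=(\bW,E(y)|_{\bW})$. Each $y_i$ can be predicted from $S$ with probability at least $2/3$. By Fano's inequality, $I(y_i;S)\ge1-H_2(1/3)>1/13$, where $H_2$ is the binary entropy. The bits $y_i$ are independent, and $\bW$ is independent of $y$, so
\[
\frac k{13}\le\sum_{i=1}^kI(y_i;S)\le I(y;S)\le H\big(E(y)|_{\bW}\,\big|\,\bW\big)\le pn.
\]
This is the stated inequality. The map $E$ is injective, so $n\ge k$, and hence $n\ge C^{-1}k(\rho k)^{1/(4q)}$. Finally, $n=O(k)$ gives $(\rho n)^{1/(4q)}=O(1)$, that is, $q=\Omega(\log n)$. \qed

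\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

We iterate the secret sharing scheme of Shamir~\cite{Sha} along a forest with $L$ levels. A sampler has to get through all $L$ levels, while a query algorithm only needs to check a fraction $\delta$ of them.

\subsection{The construction}

Choose integers $t<L$ with $\delta<t/L<\delta+\varepsilon$, and choose $\beta>0$ with $(1-2\beta)t/L\ge\delta$. Put $d=\lfloor q/t\rfloor-2$. For $q\ge q_0$ we have $d\ge2$ and
\begin{equation}\label{eq:exp}
\frac1{L(d-1)}\le\frac{\delta+\varepsilon}{q}.
\end{equation}
Let $\Sigma=\FF$ be a finite field such that $f=|\FF^*|\ge Ld/\beta$, where $\FF^*=\FF\setminus\{0\}$. Put $\rho=\beta/(2f)$.

Let $D$ be a large integer. Take a forest with $D$ roots, which form level $1$. For each $\xi\in\FF^*$, every node on levels $1,\ldots,L-1$ has $D$ children labelled $\xi$. The coordinates are the pairs $(u,\xi)$, where $u$ is a node and $\xi\in\FF^*$. Then $n=\sum_{j=1}^L(fD)^j$. This is at least $D^L$, and at most $2f$ times the number of leaves.

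An \textit{encoding} of $\sigma\in\{0,1\}$ is obtained as follows. Going down from the roots, give each node $u$ a polynomial $g_u$ of degree less than $d$. We require $g_u(0)=\sigma$ if $u$ is a root, and $g_u(0)=g_{u'}(\xi)$ if $u$ is a child of $u'$ labelled $\xi$. Write $g_u(\xi)$ in the coordinate $(u,\xi)$. In a \textit{random encoding}, each $g_u$ is chosen uniformly subject to its condition. Let $\cY$ and $\cN$ be the sets of encodings of $1$ and $0$, respectively.

\subsection{A robust algorithm}

Fix $d$ points of $\FF^*$. For a string $z$, let $\varphi_u$ be the polynomial of degree less than $d$ that agrees with $z(u,\cdot)$ at these points. Choose a uniformly random path $u_1,\ldots,u_L$ from a root to a leaf. Let $\xi_j$ be the label of $u_{j+1}$ for $j<L$, and let $\xi_L\in\FF^*$ be uniformly random. The \textit{$j$-th check} is
\[
\varphi_{u_j}(0)=z(u_{j-1},\xi_{j-1})\quad\text{and}\quad\varphi_{u_j}(\xi_j)=z(u_j,\xi_j),
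\]
where $z(u_0,\xi_0)$ stands for $1$. The algorithm performs a random set of $t$ of the $L$ checks, and accepts if they all pass. It is non-adaptive, makes at most $t(d+2)\le q$ queries, and always accepts members of $\cY$.

\begin{claim}
If $z$ is within distance $\rho n$ of some $x\in\cN$, then $\acc(z)\le1-\delta$.
\end{claim}

\begin{proof}
Let $g_u$ be the polynomials of $x$. The strings $z$ and $x$ differ on at most a fraction $2f\rho=\beta$ of the leaves, so $\varphi_{u_L}\ne g_{u_L}$ with probability at most $\beta$. Given $u_j$, the label $\xi_j$ is uniform. So the probability that, for some $j$, the polynomials $\varphi_{u_j}$ and $g_{u_j}$ are distinct but agree at $\xi_j$ is at most $Ld/f\le\beta$.

Suppose that neither event occurs and that all $L$ checks pass. Then $\varphi_{u_1}(0)=1\ne g_{u_1}(0)$. Moreover, if $j<L$ and $\varphi_{u_j}\ne g_{u_j}$, then
\[
\varphi_{u_{j+1}}(0)=\varphi_{u_j}(\xi_j)\ne g_{u_j}(\xi_j)=g_{u_{j+1}}(0).
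\]
By induction $\varphi_{u_L}\ne g_{u_L}$, a contradiction. Hence some check fails with probability at least $1-2\beta$. A given check is performed with probability $t/L$, independently of the path, and the claim follows.
\end{proof}

\subsection{Samplers}

Define $p$ by $D(2fp)^d=p$, and write $\pi=(2fp)^d$. For large $D$ we have $p<1/3$. By~\eqref{eq:exp},
\[
p\ge(2f)^{-2}D^{-1/(d-1)}\ge(2f)^{-2}n^{-(\delta+\varepsilon)/q}.
\]
Since a sampler may discard part of its sample, it suffices to rule out this value of $p$.

We make two definitions, going up from the leaves. A point $\xi\in\FF^*$ is \textit{revealed} at $u$ if $(u,\xi)\in\bW$ or some child of $u$ labelled $\xi$ is exposed. A node is \textit{exposed} if at least $d$ points are revealed at it.

By induction, each node is exposed with probability at most $\pi$. Indeed, the points are revealed at $u$ independently, each with probability at most $p+D\pi=2p$, and $\binom fd(2p)^d\le\pi$. So some root is exposed with probability at most $D\pi=p$.

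\begin{claim}
Fix $\bW$ and a node $u$ that is not exposed. In a random encoding, the conditional law of the sample in the subtree of $u$, given $g_u(0)$, does not depend on $g_u(0)$.
\end{claim}

\begin{proof}
We use induction from the leaves. Given $g_u$, the sample consists of the values $g_u(\xi)$ with $(u,\xi)\in\bW$ and of independent samples from the subtrees of the children. For a child labelled $\xi$, the law of its sample depends only on $g_u(\xi)$. If the child is not exposed, then it does not depend on $g_u$ at all. So the whole law depends only on the values of $g_u$ at the revealed points. There are at most $d-1$ of these, all non-zero. Hence the values there are uniform and independent, whatever $g_u(0)$ is.
\end{proof}

Thus the samples from random encodings of $0$ and $1$ have total variation distance at most $p<1/3$. A sampler that solves $(\cY,\cN)$ would distinguish them with advantage at least $1/3$. This proves Theorem~\ref{thm:lower} with $c=(2f)^{-2}$. \qed

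\section{Conclusion}

We have shown that the optimal exponent in Problem~\ref{prob} is $(\delta+o(1))/q$. The upper bound holds for adaptive algorithms, and the lower bound already holds for non-adaptive ones. As consequences, the worst-case sample complexity of properties with $q$-query testers is $n^{1-\Theta(1/q)}$, and the least length of a relaxed locally decodable code is $k^{1+\Theta(1/q)}$.

Several questions remain. We do not determine the constants hidden in these two $\Theta(1/q)$ terms, since the problem in Theorem~\ref{thm:lower} comes neither from a tester nor from a code. For relaxed locally decodable codes of constant rate, the number of queries now lies between $\Omega(\log n)$ and $(\log n)^{2+o(1)}$. Finally, our sampler searches over all patches, and so it is not computationally efficient. It would be interesting to know for which problems this search can be avoided.

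\end{document}
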